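\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[letterpaper,margin=3.2cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\p{\partial}
\def\bra{\langle}
\def\cet{\rangle}
\def\MM{{\mathfrak M}{\mathfrak M}(n,\Lambda,D)}
\def\MMc{\overline{{\mathfrak M}{\mathfrak M}}(n,\Lambda,D)}
\def\K{\mathcal K}
\def\Re{\operatorname{Re}}

\title{Gel'fand's Inverse Problem for Collapsing Manifolds:\\ Quantitative Stability via the Three-Ball Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the reconstruction of a limit of closed Riemannian manifolds with bounded sectional curvature and diameter from finitely many eigenvalues and the restrictions of the eigenfunctions to a ball. Lassas, Lu and Yamaguchi proved a triple-logarithmic estimate for the regular part of an orbifold limit. We give a short proof of a stronger statement: the first $J$ spectral data determine the whole space up to a Gromov-Hausdorff error $(\log J)^{-1/300}$, uniformly in the class and for every dimension of collapse. The main step is quantitative unique continuation for waves in optimal time, which we derive from the three-ball inequality for harmonic functions without Carleman estimates.
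\end{abstract}

\section{Introduction}

Let $\MM$ be the class of connected closed smooth Riemannian manifolds $M$ with
$$\dim M=n,\qquad |\sec_M|\leq \Lambda^2,\qquad {\rm diam}\,M\leq D,$$
each carrying its Riemannian measure normalized to have mass one. We write $\MMc$ for the measured Gromov-Hausdorff closure of this class. A space $(X,\mu)$ in the closure may have dimension less than $n$, and it may be singular. The Dirichlet energy $\int|df|^2d\mu$ of Lipschitz functions defines a nonpositive self-adjoint operator $\Delta$ on $L^2(X,\mu)$, the weighted Laplacian \cite{F87}. Let $0=\lambda_0<\lambda_1\leq\cdots$ be the eigenvalues of $-\Delta$, and let $\phi_0=1,\phi_1,\dots$ be an orthonormal basis of real eigenfunctions. In this setting Gel'fand's inverse problem reads as follows.

\begin{problem}
Let $U\subset X$ be an open set containing a ball $B(p,r_0)$. How accurately can $X$ be recovered from the finite interior spectral data $\{\lambda_j,\phi_j|_U\}_{j=0}^J$?
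\end{problem}

For manifolds, uniqueness from complete data follows from the boundary control method \cite{Bel,BK} and Tataru's unique continuation theorem \cite{Tat}. Under bounded geometry, continuity was proved in \cite{AKKLT}, and $\log$-$\log$ estimates that also allow noisy data in \cite{BKL2,BILL,Lu}. Kurylev, Lassas, Lu and Yamaguchi \cite{KLLY} proved uniqueness and continuity in $\MMc$. Honda and Lu \cite{HL} recently extended uniqueness to a class of RCD spaces and obtained continuity for non-collapsed manifolds with bounded Ricci curvature.

The closest work to ours is that of Lassas, Lu and Yamaguchi \cite[Theorem 1.2]{LLY}. They assume that $\dim X=n-1$, that the volume of $X$ is bounded below, that three covariant derivatives of the curvature of the approximating manifolds are bounded, and that $U$ avoids the singular set. From the data with $j\leq\delta^{-1}$ they construct a finite metric space $\widehat X$ satisfying
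\begin{equation}\label{LLY}
d_{GH}(X\setminus S_{\sigma,\delta},\widehat X)<C_1(X,\sigma)\big(\log\log|\log\delta|\big)^{-C_2},
\end{equation}
where $S_{\sigma,\delta}$ lies within distance $C_3\sigma^{1/4}$ of the singular set. Their theorem also includes the uniqueness result of \cite{KLLY}. We prove both parts, in the following stronger form.

\begin{theorem}\label{main}
There is $J_0=J_0(n,\Lambda,D,r_0)$ with the following property. Let $(X,\mu)\in\MMc$, and let $U\subset X$ be an open set containing a ball $B(p,r_0)$. For $J\geq J_0$, the data $\{\lambda_j,\phi_j|_U\}_{j=0}^J$ determine a finite metric space $\widehat X$ such that
$$d_{GH}(X,\widehat X)\leq(\log J)^{-1/300}.$$

Moreover, let $(X',\mu')\in\MMc$, and let $\Psi:U\to U'$ be a homeomorphism onto an open subset of $X'$ such that $\lambda_j'=\lambda_j$ and $\phi_j'\circ\Psi=\phi_j|_U$ for all $j$. Then $\Psi$ extends to a measure-preserving isometry $F:X\to X'$.
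\end{theorem}

Taking $J=\lfloor\delta^{-1}\rfloor$ gives \eqref{LLY} with $S_{\sigma,\delta}=\emptyset$ and with constants independent of $X$ and $\sigma$. The construction of $\widehat X$ is explicit. Besides the data, it uses only the marked point $p$ and the numbers $D,r_0$; neither the metric nor the measure on $U$ is assumed known. As in \eqref{LLY}, the data are exact. We do not treat noise, and we have not tried to optimize exponents.

The proof in \cite{LLY} passes to a limit of frame bundles, smooths its metric by the Ricci flow, and applies the Carleman-based estimates of \cite{BKL1,BILL}. It then locates the singular set and recovers the metric chart by chart using \cite{FILLN}. We need none of these steps, for two reasons.

First, unique continuation can be proved directly on $X$. By a \emph{wave} we mean a finite sum
$$u(x,t)=\sum_j\big(a_j\cos(t\sqrt{\lambda_j})+b_j\sin(t\sqrt{\lambda_j})\big)\phi_j(x),\qquad a_j,b_j\in\R.$$
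We write $P_\theta=e^{\theta\Delta}$ for the heat semigroup, acting in the variable $x$.

\begin{theorem}\label{uc}
There is $h_0=h_0(n,\Lambda,D)>0$ with the following property. Let $(X,\mu)\in\MMc$, $q\in X$, $0<T\leq3D$, $0<h<h_0$, and $\tau\geq A:=\exp(h^{-54})$. Suppose that a wave $u$ satisfies
$$|u|\leq1\ \text{ on }X\times\R,\qquad |u|\leq e^{-\tau}\ \text{ on }B(q,h^2)\times[-T,T].$$
Then there is $\theta\in(0,A/\tau]$ such that $|P_\theta u(x,0)|\leq e^{-\tau/A}$ for all $x\in B(q,T-h)$.
\end{theorem}

In imaginary time a wave is harmonic, so the logarithm of its maximum on a small ball is almost convex in the logarithm of the radius. This three-ball inequality lifts to the tangent space and is therefore unaffected by collapse. If the wave is small in a suitable region with slope $K$, the evident upper bound for its Gaussian regularization is strictly \emph{concave} in the logarithm of the radius precisely when $K>1$. Convexity then improves the bound, and the maximum principle in complex time enlarges the region. This is how the optimal speed $1$ appears.

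Second, distances can be read from the heat kernel, with no need to find the singular set. Theorem \ref{uc} lets us recognize functions concentrated in the difference of two balls. Suitable such differences have small diameter, and Varadhan's formula \cite{Var} gives the distances between them.

Several ingredients are borrowed. The Gaussian transform to an elliptic equation is due to Robbiano \cite{Rob}; his time bound was improved in \cite{Hor} and made optimal in \cite{Tat}. Iteration of regularized estimates goes back to \cite{BKL1,LL}, and hyperboloidal regions like ours occur in \cite{BILL,FO}. The three-ball inequality comes from Almgren's frequency function \cite{GL}; see \cite{Man} for its form under curvature bounds. Our maximum principle argument is a quantitative version of the one behind Kashiwara's watermelon theorem, see \cite{DKSU}. Differences of two balls are used in \cite{KLLY,LLY}, and Lemma \ref{thin} is a variant of \cite[Lemma 5.1]{FILLN}. Distances on a singular space are recovered qualitatively through Varadhan's formula in \cite{HL}. The last step of our uniqueness proof uses Belishev's algebra of distance functions \cite{BD}. To our knowledge, the derivation of the optimal time from the three-ball inequality is new.

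Section \ref{sec-pre} collects the classical facts we use, and Section \ref{sec-uc} proves Theorem \ref{uc}. Sections \ref{sec-supp} and \ref{sec-recon} contain the reconstruction.

\section{Preliminaries}\label{sec-pre}

We may assume $\Lambda,D\geq1\geq r_0$, and we exclude the trivial case where $X$ is a point. The constants $C,c>0$ and those implicit in $O(\cdot)$ depend only on $n,\Lambda,D$, and from Section \ref{sec-supp} on also on $r_0$. Balls are open, and are empty if the radius is not positive. We write $\|\cdot\|$ and $\bra\cdot,\cdot\cet$ for the norm and inner product of $L^2(X,\mu)$.

\subsection{Geometry of the limit spaces}

Every $X\in\MMc$ is a compact geodesic space. It inherits two inequalities from the approximating manifolds. The Bishop-Gromov inequality gives
\begin{equation}\label{vol}
\mu(B(x,r))\geq cr^n,\qquad 0<r\leq1.
\end{equation}
Toponogov's theorem gives the four-point condition \cite[Chapter 10]{BBI}: for distinct points $p,q,x,y$, the comparison angles in the plane of curvature $-\Lambda^2$ satisfy
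\begin{equation}\label{four}
\widetilde\angle pqx+\widetilde\angle pqy+\widetilde\angle xqy\leq2\pi.
\end{equation}

\begin{lemma}\label{thin}
Let $N\geq2$, $0<\eta\leq1$ and $\rho\geq0$, and suppose $|d(p,q)-\rho|\leq\eta$. Then the set
$$\{x\in X:\ d(x,q)\leq(N-1)\rho+\eta,\ \ d(x,p)\geq N\rho-\eta\}$$
has diameter at most $C(N,\Lambda,D)\sqrt\eta$.
\end{lemma}

\begin{proof}
This is clear if $\rho\leq4\sqrt\eta$, so assume $\rho>4\sqrt\eta$. For $x$ in the set put $a=d(p,q)$ and $b=d(q,x)$. Then $(N-1)\rho-2\eta\leq b\leq(N-1)\rho+\eta$, so $a,b\geq\rho/2$, and $a+b-d(p,x)\leq3\eta$. The hyperbolic law of cosines gives
$$1+\cos\widetilde\angle pqx=\frac{\cosh\Lambda(a+b)-\cosh\Lambda d(p,x)}{\sinh\Lambda a\,\sinh\Lambda b}\leq3\Lambda\eta\,(\coth\Lambda a+\coth\Lambda b)\leq\frac{C\eta}{\rho}.$$
Thus $\pi-\widetilde\angle pqx\leq C\sqrt{\eta/\rho}$. By \eqref{four}, two points $x,y$ of the set satisfy $\widetilde\angle xqy\leq C\sqrt{\eta/\rho}$. In the comparison triangle, this yields $d(x,y)\leq3\eta+C\rho\sqrt{\eta/\rho}$.
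\end{proof}

\subsection{The heat and wave operators}

We use spectral convergence in the following form \cite[Theorem 0.4]{F87}, \cite[Theorem 7.9]{CC}. If $M_i\in\MM$ converge to $(X,\mu)$, then $\lambda_j(M_i)\to\lambda_j$ for every $j$. Along a subsequence, orthonormal eigenbases of $M_i$ converge to an orthonormal eigenbasis of $X$, each eigenfunction converging uniformly.

Let $H(x,y,t)=\sum_je^{-\lambda_jt}\phi_j(x)\phi_j(y)$ be the heat kernel. The following estimates are standard.

\begin{lemma}\label{heat}
For $x,y\in X$, $0<t\leq1$ and $J\geq0$,
\begin{gather}
H(x,y,t)\leq Ct^{-n},\qquad J\leq C(1+\lambda_J)^n,\label{diag}\\
\big|4t\log H(x,y,t)+d(x,y)^2\big|\leq C\sqrt t.\label{var}
\end{gather}
\end{lemma}

\begin{proof}
Suppose first that $X\in\MM$. The Li-Yau inequality \cite[Theorem 2.2]{LY} says that a positive solution $v$ of the heat equation satisfies, for $1<\alpha\leq2$ and $0<t_1<t_2$,
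$$v(x,t_1)\leq v(y,t_2)\Big(\frac{t_2}{t_1}\Big)^{n\alpha/2}\exp\Big(\frac{\alpha\,d(x,y)^2}{4(t_2-t_1)}+\frac{C(t_2-t_1)}{\alpha-1}\Big).$$
Take $v=H(x,\cdot,\cdot)$, $t_1=t^{3/2}/2$, $t_2=t$ and $\alpha=1+\sqrt t$. Since $H(x,x,t_1)\geq\phi_0^2=1$, we get $4t\log H\geq-d^2-C\sqrt t$.

Next put $t'=t+2t^{3/2}$. Applying the inequality with $\alpha=2$ in each variable gives $H(x,y,t)\leq CH(x',y',t')$ for $x'\in B_1=B(x,t^{3/4})$ and $y'\in B_2=B(y,t^{3/4})$. Average over these balls, and use \eqref{vol} and the Davies-Gaffney inequality \cite{Dav}
$$\bra P_{t'}1_{B_1},1_{B_2}\cet\leq e^{-d(B_1,B_2)^2/4t'}\sqrt{\mu(B_1)\mu(B_2)}.$$
We obtain $H(x,y,t)\leq Ct^{-3n/4}\exp\big(-(d(x,y)-2t^{3/4})_+^2/4t'\big)$. This proves \eqref{var} and the first bound in \eqref{diag}. The second follows from $Je^{-\lambda_Jt}\leq\int H(x,x,t)\,d\mu$ with $t=(1+\lambda_J)^{-1}$.

Finally, the tails of the series obey the uniform bound
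\begin{equation}\label{tail}
\sum_{j>J}e^{-\lambda_jt}\phi_j(x)^2\leq e^{-\lambda_Jt/2}H(x,x,t/2)\leq Ct^{-n}e^{-\lambda_Jt/2}.
\end{equation}
Hence the heat kernels converge along with the spectra, and all the estimates pass to the limit.
\end{proof}

We also need finite propagation speed: for $f\in L^2(X,\mu)$,
\begin{equation}\label{speed}
f=0\ \text{ on }B(q,s)\quad\Longrightarrow\quad\cos(t\sqrt{-\Delta})f=0\ \text{ on }B(q,s-|t|).
\end{equation}
This is classical on manifolds. On $X$ it suffices to show $\bra\cos(t\sqrt{-\Delta})f,g\cet=0$ for continuous $f,g$ whose supports are more than $|t|$ apart. Pull $f,g$ back to $M_i$ by Gromov-Hausdorff approximations. Their Fourier coefficients and their norms converge, so the coefficient sequences converge in $\ell^2$, and the identity passes to the limit.

Let $H^1$ be the form domain of $\Delta$, with norm
$$\|g\|_{H^1}^2=\int(g^2+|dg|^2)\,d\mu=\sum_j(1+\lambda_j)\bra g,\phi_j\cet^2.$$
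The second expression gives $\|g-P_tg\|\leq\sqrt t\,\|g\|_{H^1}$. The first gives $\|\chi g\|_{H^1}\leq(1+{\rm Lip}\,\chi)\|g\|_{H^1}$ for Lipschitz $\chi:X\to[0,1]$.

\section{Quantitative unique continuation}\label{sec-uc}

In this section $h>0$ is sufficiently small in terms of $n,\Lambda,D$, and
$$K=1+h,\qquad R=h^2.$$
Waves are entire functions of time. We start with the three-ball inequality, in which the exponents must be close to their Euclidean value $1/2$.

\begin{lemma}\label{three}
Let $u$ be a wave, let $z\in X$, and put
$$S(r)=\max\{|u(x,is)|:\ x\in X,\ s\in\R,\ d(x,z)^2+s^2\leq r^2\}.$$
Then
$$S(Re^{h^6})\leq h^{-C}\,S(Re^{-h^2})^{\frac12-Ch^4}\,S(Re^{h^2})^{\frac12+Ch^4}.$$
\end{lemma}

\begin{proof}
By spectral convergence it suffices to treat a manifold $M\in\MM$. The real and imaginary parts of $u(x,is)$ are harmonic on $M\times\R$, so it suffices to prove the inequality for a real harmonic function $w$. Pull back $w$ and the product metric by the exponential map at $(z,0)$ to the ball of radius $2R$ in $\R^m$, where $m=n+1$. This leaves $S(r)$ unchanged. By the Rauch and Hessian comparison theorems, the resulting metric $g$ is uniformly equivalent to the Euclidean one, and the radial function satisfies $\nabla^2(r^2/2)=g+O(r^2)$. Adding an arbitrarily small constant, we may assume $w(0)\neq0$. Define
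$$Q(r)=r^{1-m}\int_{\p B_r}w^2,\qquad I(r)=r^{2-m}\int_{B_r}|\nabla w|^2=r^{2-m}\int_{\p B_r}w\,\p_rw.$$
Then $Q>0$ by the maximum principle. With $Y=r\nabla r$, we have Rellich's identity
$${\rm div}\big(|\nabla w|^2Y-2(Yw)\nabla w\big)=(m-2+O(r^2))|\nabla w|^2.$$
Differentiating $Q$ and $I$ and integrating this identity over $B_r$, we find
$$rQ'=2I+O(r^2)Q,\qquad rI'=2r^{3-m}\int_{\p B_r}(\p_rw)^2+O(r^2)I\geq\frac{2I^2}{Q}-Cr^2I,$$
where the last step is the Cauchy-Schwarz inequality. Thus the frequency $\mathcal N=I/Q$ satisfies $r\mathcal N'\geq-Cr^2\mathcal N$, and $e^{Cr^2}\mathcal N(r)$ is nondecreasing.

The function $\ell(\xi)=\log Q(Re^\xi)$ has derivative $2\mathcal N(Re^\xi)+O(R^2)$. Comparing its increments on the two sides of $\xi_0=2h^6$ gives
$$\ell(\xi_0)-\ell(-h^2)\leq\kappa\big(\ell(h^2)-\ell(\xi_0)\big)+C,\qquad\kappa=e^{CR^2}\,\frac{h^2+\xi_0}{h^2-\xi_0}=1+O(h^4).$$
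Since $Q\leq CS^2$ and $S$ is nondecreasing, it follows that
$$Q(Re^{\xi_0})^{1/2}\leq C\,S(Re^{-h^2})^{\frac12-Ch^4}S(Re^{h^2})^{\frac12+Ch^4}.$$
Finally, apply the local $L^2$--$L^\infty$ estimate for uniformly elliptic equations in divergence form \cite[Theorem 8.17]{GT} on balls of radius $ch^6R$. As $rQ'\geq-Cr^2Q$, we have $Q(r)\leq CQ(Re^{\xi_0})$ for $r\leq Re^{\xi_0}$, and so
$$S(Re^{h^6})^2\leq C(h^6R)^{-m}\int_{B_{Re^{\xi_0}}}w^2\leq Ch^{-6m}Q(Re^{\xi_0}).\qedhere$$
\end{proof}

For $\tau>0$ and $\zeta\in\mathbb C$, define the Gaussian regularization
$$G_\tau u(x,\zeta)=\sqrt{\frac\tau\pi}\int_\R e^{-\tau(\zeta-t)^2}u(x,t)\,dt.$$
It multiplies the $j$-th mode by $e^{-\lambda_j/4\tau}$, so $G_\tau u=P_{1/4\tau}u$ is again a wave. The kernel has mass at most $e^{-\tau r^2}$ outside $(-r,r)$. Hence, if $|u(x,\cdot)|\leq1$ on $\R$ and $|u(x,\cdot)|\leq e^{-\tau T^2}$ on $(-T,T)$ for some $T\geq0$, then
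\begin{equation}\label{gauss}
|G_\tau u(x,t+is)|\leq2\exp\big(\tau[s^2-(T-|t|)_+^2]\big).
\end{equation}

The next lemma carries smallness slightly beyond the boundary of a lens-shaped region. We write $|(a,t)|=\sqrt{a^2+t^2}$.

\begin{lemma}\label{local}
Let $z\in X$, $\tau\geq h^{-28}$, and $a,b\in\R$ with $|(a,b)|=(1+h^{50})R$. Suppose that a wave $u$ satisfies $|u|\leq1$ on $X\times\R$, and $|u|\leq e^{-\tau}$ on
$$\{(x,t):\ Kd(x,z)+|(a,t)|\leq(K+1)R\}.$$
Then $|G_\tau u(x,b)|\leq\exp(-h^{28}\tau)$ whenever $d(x,z)\leq R$.
\end{lemma}

\begin{proof}
Reversing time if necessary, assume $b\geq0$. We measure lengths and times in units of $R$. Then $v=G_\tau u$ is the regularization with parameter $\nu=R^2\tau\geq h^{-24}$, and $|u|\leq e^{-9\nu}$ on the lens $Kd(x,z)+|(a,t)|\leq K+1$.

\smallskip
{\bf Step 1.} We first gain in imaginary time. For $d=d(x,z)\leq e^{h^2}$, use \eqref{gauss} with $T^2=((K+1-Kd)^2-a^2)_+\leq9$ to get
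$$|v(x,is)|\leq2\exp\big(\nu[s^2+a^2-(K+1-Kd)^2]\big).$$
The function $d^2+(K+1-Kd)^2$ decreases up to $d=1+h/(K^2+1)$, which exceeds $e^{h^2}$. Therefore the maximal function $S$ of Lemma \ref{three}, formed with $v$, satisfies
$$S(r)\leq2\exp\big(\nu[a^2-(K+1-Kr)^2]\big),\qquad r\leq e^{h^2}.$$
Now
$$(K+1-Ke^\xi)^2=1-2K\xi+K(K-1)\xi^2+O(|\xi|^3),$$
and at $\xi=\pm h^2$ this equals $1\mp2Kh^2+Kh^5+O(h^6)$. Lemma \ref{three} and $a^2+b^2=1+O(h^{50})$ give
$$\nu^{-1}\log S(e^{h^6})\leq a^2-1-Kh^5+O(h^6)\leq-b^2-h^5/2.$$
Since $1+h^6\leq e^{2h^6}$, we conclude that
\begin{equation}\label{gain}
\nu^{-1}\log|v(x,is)|\leq-b^2-h^5/2\qquad\text{for }\ d(x,z)\leq1,\ \ |s|\leq h^3.
\end{equation}

{\bf Step 2.} We transfer this gain to the real time $b$. Fix $x$ with $d(x,z)\leq1$, and consider the subharmonic function
$$\varphi(\zeta)=\nu^{-1}\log|v(x,\zeta)|+\Re(\zeta-b)^2.$$
Put $\eta=h^{12}$ and $T=(b-\eta^2)_+$. If $T>0$, then $a^2+T^2\leq a^2+b^2-\eta^4\leq1$, so $\{x\}\times(-T,T)$ lies in the lens. By \eqref{gauss}, in either case,
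$$\varphi(t+is)\leq(t-b)^2-(T-t)_+^2+\nu^{-1}\log2\leq4\eta^2\qquad\text{for }\ 0\leq t\leq b+\eta.$$
By \eqref{gain}, $\varphi(is)\leq-h^5/2$ for $|s|\leq h^3$.

Let $\kappa=h^6/2$. The harmonic function
$$\omega(\zeta)=\Re\frac{\kappa}{\zeta+\kappa}-\frac{\kappa}{b+\eta+\kappa}$$
is positive exactly on the open disc with diameter $[-\kappa,b+\eta]$. Let $\mathcal D$ be the part of this disc in $\Re\zeta>0$. On the circular part of $\p\mathcal D$ we have $\omega=0$. On the straight part we have $\omega\leq1$ and $|\zeta|^2\leq\kappa(b+\eta)\leq h^6$. Hence $\varphi+h^5\omega/2\leq4\eta^2$ on $\p\mathcal D$, and by the maximum principle on $\overline{\mathcal D}$. Since $b\in\overline{\mathcal D}$ and $\omega(b)\geq\kappa\eta/2=h^{18}/4$,
$$\nu^{-1}\log|v(x,b)|=\varphi(b)\leq4h^{24}-h^{23}/8\leq-h^{24}.$$
As $h^{24}\nu=h^{28}\tau$, the lemma follows.
\end{proof}

The lenses fit inside larger regions of the same shape by the triangle inequality, so the iteration requires no coordinates.

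\begin{proof}[Proof of Theorem \ref{uc}]
It is enough to prove the conclusion on $B(q,T-(3D+3)h)$ with $A=\exp(h^{-53})$, and then to replace $h$ by $h/(3D+3)$. We may assume $T>3h$. Put
$$a_k=T-h-kh^{52},\qquad\tau_k=h^{28k}\tau,\qquad 0\leq k\leq k_*,$$
where $k_*$ is the last index with $a_k\geq h$. As $k_*\leq3Dh^{-52}$, we have $\tau_{k_*}\geq\tau/A\geq1$, and so $\tau_k\geq h^{-28}$ for $k<k_*$. Define $u_0=u$ and $u_{k+1}=G_{\tau_k}u_k$. Then $|u_k|\leq1$, and $u_{k+1}=G_{\tau^*}u$ with $1/\tau^*=\sum_{i\leq k}1/\tau_i$, so that $\tau_k/2\leq\tau^*\leq\tau_k$. We show by induction that
$$|u_k|\leq e^{-\tau_k}\quad\text{on }\ \Omega_k=\{(x,t):\ Kd(x,q)+|(a_k,t)|\leq T-h\}.$$
This holds for $k=0$, because $\Omega_0=\{(q,0)\}$. Assume it for some $k<k_*$, and let $(x_0,t_0)\in\Omega_{k+1}$.

If $d(x_0,q)<R$, then $|u(x_0,\cdot)|\leq e^{-\tau}$ on $(t_0-h,t_0+h)$. Hence \eqref{gauss} gives $|u_{k+1}(x_0,t_0)|\leq2e^{-h^2\tau_k/2}\leq e^{-\tau_{k+1}}$.

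Otherwise, take $z$ on a shortest path from $x_0$ to $q$ with $d(x_0,z)=R$. Let $(a,b)$ be the vector of length $(1+h^{50})R$ in the direction of $(a_k,t_0)$; this length is less than $a_k$. For $(x,t)$ in the lens of Lemma \ref{local},
\begin{align*}
Kd(x,q)+|(a_k,t_0-b+t)|&\leq Kd(z,q)+|(a_k,t_0)-(a,b)|+(K+1)R\\
&=Kd(x_0,q)+|(a_k,t_0)|-h^{52}\\
&\leq Kd(x_0,q)+|(a_{k+1},t_0)|\leq T-h.
\end{align*}
So the lens, translated in time by $t_0-b$, lies in $\Omega_k$. Lemma \ref{local} applied to the wave $u_k(x,t_0-b+t)$ gives $|u_{k+1}(x_0,t_0)|\leq e^{-\tau_{k+1}}$, completing the induction.

Since $a_{k_*}<2h$, the set $\Omega_{k_*}$ contains $B(q,T-(3D+3)h)\times\{0\}$. Also $u_{k_*}=P_\theta u$ with $\theta\leq1/\tau_{k_*}\leq A/\tau$.
\end{proof}

\section{Determination of supports}\label{sec-supp}

From now on $J$ is sufficiently large in terms of $n,\Lambda,D,r_0$, and
$$h=(\log J)^{-1/60},\qquad\theta=\exp(-h^{-55}),\qquad\e=\exp(-h^{-2}).$$
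Let $E$ be the span of $\phi_0,\dots,\phi_J$, and let $\Pi$ be the orthogonal projection onto $E$. We identify $f\in E$ with its vector of coefficients $f_j=\bra f,\phi_j\cet$. By \eqref{diag} we have $\lambda_J\geq\theta^{-3}$, and then \eqref{tail} gives
\begin{equation}\label{tail2}
\sum_{j>J}e^{-\lambda_j\theta}\phi_j(x)^2\leq\exp(-\theta^{-3/2}).
\end{equation}
This is much smaller than the lower bound $e^{-C/\theta}$ for $H(\cdot,\cdot,\theta)$. Thus, by \eqref{var}, the known function
$$\widetilde d(y,y')=\Big|4\theta\log\sum_{j\leq J}e^{-\lambda_j\theta}\phi_j(y)\phi_j(y')\Big|^{1/2},\qquad y,y'\in U,$$
satisfies $|\widetilde d-d|\leq C\theta^{1/4}\leq h^2$. For $q\in B(p,3r_0/4)$, the set $V_q=\{y\in U:\widetilde d(y,q)\leq h/3\}$ therefore satisfies $B(q,h^2)\subset V_q\subset B(q,h/2)$.

\begin{definition}
For $f\in E$, let $u_f(x,t)=\sum_{j\leq J}e^{-\lambda_j\theta}f_j\cos(t\sqrt{\lambda_j})\phi_j(x)$. For $q\in B(p,3r_0/4)$ and $s\leq3D$, set
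$$Z(q,s)=\big\{f\in E:\ \|f\|\leq1,\ \ |u_f(y,t)|\leq\exp(-\theta^{-1/2})\ \text{ for all }y\in V_q,\ |t|\leq s\big\}.$$
\end{definition}

This is a compact convex subset of $\R^{J+1}$ determined by the data. It describes the functions that almost vanish on $B(q,s)$.

\begin{lemma}\label{Z}
{\rm(1)} If $f\in L^2(X,\mu)$ vanishes on $B(q,s+h)$ and $\|f\|\leq1$, then $\Pi f\in Z(q,s)$.

{\rm(2)} If $f\in Z(q,s)$, and $g\in H^1$ vanishes outside $B(q,s-h)$, then $|\bra f,g\cet|\leq\e\|g\|_{H^1}$.
\end{lemma}

\begin{proof}
(1) Let $y\in V_q$ and $|t|\leq s$. By \eqref{speed}, the function $w=\cos(t\sqrt{-\Delta})f$ vanishes on $B(q,h)\supset B(y,h/2)$, and $\|w\|\leq1$. Since $u_{\Pi f}(y,t)=\Pi P_\theta w(y)$, the estimates \eqref{var} and \eqref{tail2} give
$$|u_{\Pi f}(y,t)|\leq\exp\Big(-\frac{h^2}{16\theta}+\frac{C}{\sqrt\theta}\Big)+\exp\Big(-\frac{\theta^{-3/2}}2\Big)\leq\exp(-\theta^{-1/2}).$$

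(2) We may assume $s>h$. By the Cauchy-Schwarz inequality and \eqref{diag}, we have $|u_f(x,t)|\leq H(x,x,2\theta)^{1/2}\leq\theta^{-n}$. Apply Theorem \ref{uc} to $\theta^nu_f$ with $T=s$ and $\tau=\theta^{-1/2}$, noting that $A\leq\theta^{-1/6}$. As $u_f(\cdot,0)=P_\theta f$, we obtain a time $t\leq2\theta^{1/3}$ such that $|P_tf|\leq\theta^{-n}\exp(-\theta^{-1/3})$ on $B(q,s-h)$. Hence
$$|\bra f,g\cet|\leq|\bra P_tf,g\cet|+\|g-P_tg\|\leq\big(\theta^{-n}\exp(-\theta^{-1/3})+\sqrt t\,\big)\|g\|_{H^1}\leq\e\|g\|_{H^1}.\qedhere$$
\end{proof}

\section{Reconstruction of the metric}\label{sec-recon}

Put $N=4D/r_0$. We label a point $x\in X$ by a point of $U$ lying approximately at the fraction $1/N$ of a shortest path from $p$ to $x$. Let $U_0=\{y\in U:\widetilde d(p,y)\leq r_0/2\}$, and choose a finite set $\Gamma\subset U_0$ such that every $y\in U_0$ satisfies $\widetilde d(y,q)\leq2h^2$ for some $q\in\Gamma$. For $q\in\Gamma$, write $\rho=\widetilde d(p,q)$, and define the slices
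$$X_k(q)=\{x\in X:\ d(x,q)\leq(N-1)\rho+kh,\ \ d(x,p)\geq N\rho-kh\},\qquad1\leq k\leq9.$$
They increase with $k$, and Lemma \ref{thin} gives
\begin{equation}\label{diam}
{\rm diam}\,X_9(q)\leq C\sqrt h.
\end{equation}
The slices $X_1(q)$, $q\in\Gamma$, cover $X$. Indeed, given $x$, take $y$ on a shortest path from $p$ to $x$ with $d(p,y)=d(p,x)/N\leq r_0/4$. Then $y\in U_0$, so $d(y,q)\leq3h^2$ for some $q\in\Gamma$. Thus $|\rho-d(p,x)/N|\leq4h^2$, and $x\in X_1(q)$.

The slices are unknown, but the following compact convex sets are determined by the data:
$$\K_k(q)=\big\{f\in Z(p,N\rho-kh):\ |\bra f,g\cet|\leq2\e\ \text{ for all }g\in Z(q,(N-1)\rho+kh)\big\}.$$
They describe the functions concentrated in the slices. For $x\in X$, let $b_x=(h-d(x,\cdot))_+$. Then $\|b_x\|\leq1$, $\|b_x\|_{H^1}\leq2$, and $\int b_x\,d\mu\geq ch^{n+1}$ by \eqref{vol}.

\begin{lemma}\label{K}
Let $q\in\Gamma$ and $3\leq k\leq7$.

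{\rm(1)} If $x\in X_{k-2}(q)$, then $\Pi b_x\in\K_k(q)$.

{\rm(2)} If $f\in\K_k(q)$ and $g\in H^1$ is continuous, then
$$|\bra f,g\cet|\leq\sup_{X_{k+2}(q)}|g|+4\e h^{-1}\|g\|_{H^1},$$
where the supremum over the empty set is zero.
\end{lemma}

\begin{proof}
Write $s_1=N\rho-kh$ and $s_2=(N-1)\rho+kh$. In (1), the function $b_x$ vanishes on $B(p,s_1+h)$ and outside $B(q,s_2-h)$. The two conditions defining $\K_k(q)$ thus follow from the two parts of Lemma \ref{Z}.

For (2), let $\chi=\min\{1,h^{-1}(s_1-h-d(p,\cdot))_+\}$ and $B=B(q,s_2+h)$, and split
$$g=\chi g+1_{X\setminus B}(1-\chi)g+1_B(1-\chi)g=:g_1+g_2+g_3.$$
Lemma \ref{Z}(2) gives $|\bra f,g_1\cet|\leq2\e h^{-1}\|g\|_{H^1}$. By Lemma \ref{Z}(1), $\Pi g_2\in\|g_2\|\,Z(q,s_2)$, so $|\bra f,g_2\cet|\leq2\e\|g\|$. Finally, $g_3$ vanishes outside $X_{k+2}(q)$, and $\int|f|\,d\mu\leq1$.
\end{proof}

\begin{definition}
Let $\widehat X$ be the set of $q\in\Gamma$ for which some $f\in\K_3(q)$ has $f_0\geq\sqrt\e$. For $q,q'\in\widehat X$, put
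$$\widehat H(q,q')=\max\Big\{\sum_{j\leq J}e^{-\lambda_jh}f_jf_j':\ f\in\K_7(q),\ f'\in\K_7(q')\Big\},\qquad\widehat d=|4h\log\widehat H|^{1/2}.$$
\end{definition}

\begin{proposition}\label{dist}
The slices $X_1(q)$, $q\in\widehat X$, cover $X$. For each $q\in\widehat X$ there is a point $x_q\in X_5(q)$, and
$$|\widehat d(q,q')-d(x_q,x_{q'})|\leq Ch^{1/4},\qquad q,q'\in\widehat X.$$
\end{proposition}

\begin{proof}
Note that $f_0=\bra f,1\cet$. If $x\in X_1(q)$, then $\Pi b_x\in\K_3(q)$ and $\bra\Pi b_x,1\cet\geq ch^{n+1}\geq\sqrt\e$, so $q\in\widehat X$. This proves the first claim. If $X_5(q)$ is empty, then Lemma \ref{K}(2) with $g=1$ gives $f_0\leq4\e/h<\sqrt\e$ on $\K_3(q)$, so $q\notin\widehat X$. This proves the second.

Let $H_-$ and $H_+$ be the minimum and maximum of $H(\cdot,\cdot,h)$ on $X_9(q)\times X_9(q')$. By \eqref{var} and \eqref{diam},
\begin{equation}\label{Hpm}
4h\log H_\pm=-d(x_q,x_{q'})^2+O(\sqrt h).
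\end{equation}
The sum defining $\widehat H$ equals $\bra f,P_hf'\cet$. We may test it with $f=\Pi b_{x_q}$ and $f'=\Pi b_{x_{q'}}$, by Lemma \ref{K}(1). The functions $b_{x_q}$ and $b_{x_{q'}}$ are nonnegative and supported in $X_9(q)$ and $X_9(q')$, so
$$\widehat H(q,q')\geq\bra b_{x_q},P_hb_{x_{q'}}\cet-e^{-\lambda_Jh}\geq ch^{2n+2}H_--\e.$$
For the upper bound, apply Lemma \ref{K}(2) first to $f$ with $g=P_hf'$. Then, for $x\in X_9(q)$, write $P_hf'(x)=\bra f',H(x,\cdot,h)\cet$ and apply it to $f'$ with $g=H(x,\cdot,h)$. Both choices of $g$ have $H^1$ norm at most $h^{-C}$, by \eqref{diag} and $(1+\lambda)e^{-\lambda h}\leq h^{-1}$. Hence
$$\widehat H(q,q')\leq H_++h^{-C}\e.$$
Since $H_\pm\geq e^{-C/h}$ and $\e=e^{-1/h^2}$, the terms with $\e$ are negligible in both bounds. Thus $\widehat H>0$, and \eqref{Hpm} holds with $\widehat H$ in place of $H_\pm$. Taking square roots finishes the proof.
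\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta=h^{1/5}/3$. For large $J$, the error in Proposition \ref{dist} is at most $\eta$. Define $d_{\widehat X}(q,q)=0$, and $d_{\widehat X}(q,q')=\widehat d(q,q')+3\eta$ for $q\neq q'$. Then
$$2\eta\leq d_{\widehat X}(q,q')-d(x_q,x_{q'})\leq4\eta\qquad\text{for }\ q\neq q',$$
so $d_{\widehat X}$ satisfies the triangle inequality and is a metric. By Proposition \ref{dist} and \eqref{diam}, the relation $x\in X_9(q)$ is a correspondence between $X$ and $\widehat X$ with distortion at most $4\eta+C\sqrt h\leq6\eta$. Therefore
$$d_{GH}(X,\widehat X)\leq3\eta=(\log J)^{-1/300}.$$

We turn to complete data. The heat kernels of $X$ and $X'$ agree under $\Psi$, so $\Psi$ preserves distances by \eqref{var}. Decrease $r_0$ so that also $B(\Psi p,r_0)\subset U'$. Let $W:L^2(X,\mu)\to L^2(X',\mu')$ be the unitary map with $W\phi_j=\phi_j'$. Since the sets $Z$ are defined from the data, $W$ maps $Z(q,s)$ onto the corresponding set $Z'(\Psi q,s)$ for every large $J$.

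Let $q\in B(p,3r_0/4)$ and $0<s\leq D$. Suppose that $f$ vanishes on $B(q,s)$ and $\|f\|\leq1$. By Lemma \ref{Z}(1), $W\Pi f\in Z'(\Psi q,s-h)$. Letting $J\to\infty$ in Lemma \ref{Z}(2), we see that $Wf$ is orthogonal to all Lipschitz functions with compact support in $B(\Psi q,s)$. So $Wf$ vanishes on this ball. By symmetry, $W$ intertwines the orthogonal projections given by multiplication with the indicators of $X\setminus B(q,s)$ and $X'\setminus B(\Psi q,s)$. Integrating over $s\in(0,D]$ shows that $W$ intertwines multiplication by $d(q,\cdot)$ and by $d(\Psi q,\cdot)$.

The functions $d(q,\cdot)$, $q\in B(p,3r_0/4)$, separate points. Indeed, two points that they do not separate lie in a common slice for every large $J$, and so coincide by \eqref{diam}. The same holds on $X'$. Both measures have full support, so the operator norm of multiplication by a continuous function is its maximum norm. By the Stone-Weierstrass theorem, conjugation by $W$ is therefore an algebra isomorphism between $C(X)$ and $C(X')$. Such an isomorphism is induced by a homeomorphism $F:X\to X'$; that is,
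$$W\big((\varphi\circ F)f\big)=\varphi\,Wf,\qquad\varphi\in C(X'),\ f\in L^2(X,\mu).$$
Since $W1=1$, we get $W(\varphi\circ F)=\varphi$. Pairing with $1$ shows that $F$ preserves the measure, and taking $\varphi=\phi_j'$ shows that $\phi_j'\circ F=\phi_j$. Thus $F$ preserves the heat kernel, and it is an isometry by \eqref{var}. Finally, for $y\in U$ the heat kernel $H'$ of $X'$ satisfies $H'(Fy,\Psi y,t)=H(y,y,t)$ for all $t>0$, so \eqref{var} gives $Fy=\Psi y$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKKLT} M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, \emph{Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem}, Invent. Math. 158 (2004), 261--321.

\bibitem{Bel} M. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR 297 (1987), 524--527.

\bibitem{BD} M. Belishev, M. Demchenko, \emph{Elements of noncommutative geometry in inverse problems on manifolds}, J. Geom. Phys. 78 (2014), 29--47.

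\bibitem{BK} M. Belishev, Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. PDE 17 (1992), 767--804.

\bibitem{BKL1} R. Bosi, Y. Kurylev, M. Lassas, \emph{Stability of the unique continuation for the wave operator via Tataru inequality and applications}, J. Differential Equations 260 (2016), 6451--6492.

\bibitem{BKL2} R. Bosi, Y. Kurylev, M. Lassas, \emph{Reconstruction and stability in Gel'fand's inverse interior spectral problem}, Anal. PDE 15 (2022), 273--326.

\bibitem{BBI} D. Burago, Y. Burago, S. Ivanov, \emph{A course in metric geometry}, AMS, 2001.

\bibitem{BILL} D. Burago, S. Ivanov, M. Lassas, J. Lu, \emph{Quantitative stability of Gel'fand's inverse boundary problem}, arXiv:2012.04435.

\bibitem{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000), 37--74.

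\bibitem{Dav} E. B. Davies, \emph{Heat kernel bounds, conservation of probability and the Feller property}, J. Anal. Math. 58 (1992), 99--119.

\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann, \emph{On the linearized local Calder\'on problem}, Math. Res. Lett. 16 (2009), 955--970.

\bibitem{FILLN} C. Fefferman, S. Ivanov, M. Lassas, J. Lu, H. Narayanan, \emph{Reconstruction and interpolation of manifolds II: Inverse problems with partial data for distances observations and for the heat kernel}, arXiv:2111.14528.

\bibitem{FO} S. Filippas, L. Oksanen, \emph{On the blowup of quantitative unique continuation estimates for waves and applications to stability estimates}, arXiv:2502.13040.

\bibitem{F87} K. Fukaya, \emph{Collapsing of Riemannian manifolds and eigenvalues of Laplace operator}, Invent. Math. 87 (1987), 517--547.

\bibitem{GL} N. Garofalo, F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986), 245--268.

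\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{HL} S. Honda, J. Lu, \emph{Gel'fand's inverse problem under Ricci curvature bounds}, arXiv:2602.14527.

\bibitem{Hor} L. H\"ormander, \emph{A uniqueness theorem for second order hyperbolic differential equations}, Comm. PDE 17 (1992), 699--714.

\bibitem{KLLY} Y. Kurylev, M. Lassas, J. Lu, T. Yamaguchi, \emph{Inverse spectral problems for collapsing manifolds I: Uniqueness and stability}, arXiv:1209.5875.

\bibitem{LLY} M. Lassas, J. Lu, T. Yamaguchi, \emph{Inverse spectral problems for collapsing manifolds II: Quantitative stability of reconstruction for orbifolds}, arXiv:2404.16448.

\bibitem{LL} C. Laurent, M. L\'eautaud, \emph{Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves}, J. Eur. Math. Soc. 21 (2019), 957--1069.

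\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem{Lu} J. Lu, \emph{Stability of Gel'fand's inverse interior spectral problem for Schr\"odinger operators}, arXiv:2507.15560.

\bibitem{Man} D. Mangoubi, \emph{The effect of curvature on convexity properties of harmonic functions and eigenfunctions}, J. London Math. Soc. 87 (2013); arXiv:1112.4352.

\bibitem{Rob} L. Robbiano, \emph{Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques}, Comm. PDE 16 (1991), 789--800.

\bibitem{Tat} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. PDE 20 (1995), 855--884.

\bibitem{Var} S. R. S. Varadhan, \emph{On the behavior of the fundamental solution of the heat equation with variable coefficients}, Comm. Pure Appl. Math. 20 (1967), 431--455.

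\end{thebibliography}

\end{document}
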